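\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bL}{\overline{\mathcal L}}
\newcommand{\fC}{\mathfrak C}
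\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fX}{\mathfrak X}

\begin{document}
\title{Azumaya algebras on rigid analytic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer Grothendieck's question on Brauer groups for reduced, quasi-compact and separated rigid analytic surfaces in characteristic zero: every torsion class in $\HH^2_{\et}(X,\Gm)$ comes from an Azumaya algebra. For a smooth surface over an algebraically closed field, a class of order $n$ comes from an algebra of degree $n$. The algebra is first built outside finitely many residue classes of a formal model. It is then reglued, by automorphisms close to the identity, until it extends. The surface need not be algebraic, and the residue characteristic may divide $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

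The purpose of this paper is to represent the torsion classes of $\HH^2_{\et}(X,\Gm)$ by Azumaya algebras, when $X$ is a rigid analytic surface over a non-archimedean field $K$ of characteristic zero. On a rigid space, as on a scheme, the Morita classes of Azumaya algebras form a subgroup $\Br(X)$ of $\HH^2_{\et}(X,\Gm)$, and the class of an algebra of degree $r$ is killed by $r$. Grothendieck's question \cite{Gro} is whether $\Br(X)$ is the whole torsion subgroup $\Br'(X)$. Its quantitative form is the period-index problem. It compares the order of a class, called the period, with the index, which is the greatest common divisor of the degrees of the algebras in that class.

For schemes, Gabber proved $\Br=\Br'$ in the affine case \cite{Gab}, and later in the presence of an ample line bundle (see \cite{dJG}). Separated algebraic surfaces were settled by Grothendieck \cite{Gro}, Schr\"oer \cite{Sch01} and Mathur \cite{Mat}. For smooth ones the answer is optimal.

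\begin{theorem}[\cite{Gro,dJ}]\label{algebraic}
On a smooth algebraic surface over an algebraically closed field of characteristic zero, every class of order $n$ in $\HH^2_{\et}(X,\Gm)$ is represented by an Azumaya algebra of degree $n$.
\end{theorem}

One finds the algebra over the function field, and spreads it out by means of a reflexive hull. An analytic surface may have no curves and no non-constant meromorphic functions, so this argument has no analytic counterpart. Over the complex numbers, the equality $\Br=\Br'$ was obtained for tori by Elencwajg and Narasimhan \cite{EN}. Huybrechts and Schr\"oer \cite{HS} proved it for K3 surfaces using twistor spaces, and their argument also identifies period and index (see \cite{Hot}). Schr\"oer \cite{Sch05} then treated the compact complex surfaces with $b_1\neq1$ and the known ones with $b_1=1$, through topology and the classification of surfaces.

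In rigid geometry, the affinoid and projective cases follow from Gabber's theorems by comparison. We know of no general result for non-algebraic proper surfaces. The closest method is that of de Jong \cite{dJ}, who modifies an Azumaya algebra on a special fibre until its deformations are unobstructed (see also \cite[\S3.2]{Mat} and \cite[\S2]{Bra}). It requires the class to extend to a model of $X$, whereas a class may be ramified along the special fibre, even wildly.

We therefore keep the class $\alpha$ on the generic fibre, and use a formal model $\fX$ only to measure the size of automorphisms. It is not hard to construct an $\alpha$-twisted vector bundle $E$ outside the residue classes of finitely many closed points of $\fX$. In general $E$ does not extend to these residue classes. We call it \emph{approximately extendable} at a point if it extends there after an arbitrarily small local change of gluing, of determinant one. Our first intermediate result says that this local property is enough.

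\begin{proposition}[Proposition \ref{correction}]
If $E$ is approximately extendable at each missing point, then $X$ carries an $\alpha$-twisted vector bundle of the same rank as $E$.
\end{proposition}

Next we show that a suitable $E$ has this property, by approximating its gluing matrices by meromorphic ones. This gives our main result.

\begin{theorem}\label{mainintro}
Let $X$ be a reduced, quasi-compact and separated rigid space of pure dimension two over $K$, and let $\alpha\in\HH^2_{\et}(X,\Gm)$ have finite order $n$.
\begin{enumerate}
\item The class $\alpha$ is represented by an Azumaya algebra whose degree is a power of $n$. In particular $\Br(X)=\Br'(X)$.
\item If $K$ is algebraically closed, then $\alpha$ is represented by an algebra of degree $mn$ for every $m\geq2$. In particular its index equals its period.
\item If $K$ is algebraically closed and $X$ is smooth, then $\alpha$ is represented by an algebra of degree $n$.
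\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item Part (3) is the exact analogue of Theorem \ref{algebraic}, and the degree cannot be lowered. It covers all smooth proper surfaces, among them non-algebraic K3, abeloid, elliptic and Hopf surfaces.
\item Nothing is assumed on the reduction of $X$ or on the ramification of $\alpha$. The proof uses neither resolution of singularities nor a classification of surfaces.
\item We do not obtain degree $n$ on singular surfaces, and we do not treat fields of positive characteristic.
\end{itemize}
\end{remark}

We now indicate where the tools come from. The small automorphisms of $E$ are filtered by congruence subgroups, whose graded pieces are one coherent sheaf $\bL$ on a thickening of the special fibre. This is a non-commutative form of the d\'evissage of $\Gm$ by principal units, used by van der Put \cite{vdP} and Heuer \cite{Heu} for line bundles and by Gilles and Junger \cite{GJ} in higher degrees. Realizing the local changes of gluing globally meets a sequence of obstructions in $\HH^2(\bL)$. We cancel them all with one finite-dimensional family of modifications at auxiliary points. The idea of removing such obstructions by local modifications goes back to Artamkin \cite{Art}, and to de Jong \cite{dJ} in the twisted case. The local analysis uses the splitting trick of Quillen \cite{Qui} and, for part (1), a stabilization in $K$-theory in the manner of \cite{Gab}. Part (3) needs a further argument (Lemma \ref{bezout}), because an algebra of degree $n$ may be generically a division algebra and then contains no elementary matrices.

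Section 2 introduces the congruence filtration and states an existence theorem for twisted bundles under a hypothesis $(\mathbf H_r)$. Section 3 puts a bundle in normal form around a missing point, and Section 4 deduces that it is approximately extendable. The global correction is carried out in Section 5. The hypothesis $(\mathbf H_r)$ is checked in Section 6.

\subsubsection*{Notation and conventions}
The field $K$ has characteristic zero and is complete for a non-trivial non-archimedean absolute value. Its ring of integers is $\OO_K$, with maximal ideal $\mathfrak m_K$. Throughout, $X$ and $\alpha$ are as in Theorem \ref{mainintro}.

Formal models are admissible formal $\OO_K$-schemes, and we use the following facts from \cite[\S\S4--5]{BL}. There is a model $\fX$ of $X$ on which finitely many given quasi-compact opens of $X$ come from opens. Every model of $X$ is separated. A vector bundle on the generic fibre $\fU_\eta$ of an open $\fU\subset\fX$ has a coherent lattice on $\fU$. The points and components of $\fX$ are those of its special fibre, which has pure dimension two. For $\fV=\Spf A$ and $f\in A$, we put $A_K=A\otimes K$ and $\fV_f=\Spf A\langle1/f\rangle$.

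We fix a $\Gm$-gerbe on $X_{\et}$ of class $\alpha$. A \emph{twisted bundle} is a locally free sheaf of weight one and constant positive rank on this gerbe (see \cite{Lie}). Bundles and morphisms ``over $\fU$'' are always defined on $\fU_\eta$. If $E$ has rank $r$, then $\mathcal End(E)$ is an Azumaya algebra of degree $r$ and class $\alpha$, whose reduced norm we write $\det$. On an affinoid, $\Hom(E,-)$ identifies twisted bundles with finite projective right $\End(E)$-modules of constant positive rank. Sections over an affinoid carry their Banach topology. Finally, $\mathrm E_m(B)\subset\GL_m(B)$ is the subgroup generated by the elementary matrices $e_{ij}(b)$.

\section{Twisted bundles and formal models}

In this section we attach two structures to a twisted bundle over an open $\fU$ of a model $\fX$. The first lives at the generic points of $\fU$, and the second is a filtration on automorphisms.

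\subsection{Generic markings}
For a vector bundle $\mathcal V$ on $\fU_\eta$, put $\mathcal V_\gen=\varinjlim\Gamma(\fW_\eta,\mathcal V)$, where $\fW$ runs over the dense opens of $\fU$.

\begin{lemma}\label{generic}
The ring $\OO_\gen$ is a finite product of fields. If $K$ is algebraically closed, they have cohomological dimension at most two.
\end{lemma}

\begin{proof}
The ring is a product over the generic points, so we may assume that $\fU=\Spf A$ is irreducible. A Noether normalization of the special fibre lifts to a finite map $\OO_K\langle T_1,T_2\rangle\to A$. The opens $\fU_f$, for $f\in\OO_K\langle T_1,T_2\rangle$ of Gauss norm one, are cofinal. Hence $\OO_\gen$ is a reduced finite algebra over
\[\kappa=\varinjlim_f K\langle T_1,T_2\rangle\langle1/f\rangle.\]
This is a henselian valued field in which $K(T_1,T_2)$ is dense. Its absolute Galois group is therefore a closed subgroup of that of $K(T_1,T_2)$.
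\end{proof}

Thus $\mathcal End(E)_\gen$ is a product of central simple algebras, to which we will apply the following known facts.

\begin{lemma}\label{K1}
Let $D$ be a central simple algebra of degree $q$ over a field $L$ of characteristic zero.
\begin{enumerate}
\item \cite[\S20]{Dra} For $m\geq2$, the kernel of $\GL_m(D)\to K_1(D)$ is $\mathrm E_m(D)$.
\item \cite[\S23]{Dra} The kernel $SK_1(D)$ of $\det\colon K_1(D)\to L^\times$ is killed by $q$.
\item If $L$ has cohomological dimension at most two, then $\det\colon D^\times\to L^\times$ is surjective \cite[Corollary 24.9]{Sus} and $SK_1(D)=0$ \cite{Yan,GB}.
\end{enumerate}
\end{lemma}

Part (1) is usually stated for a division algebra $D_0$. For $D=M_k(D_0)$ one has $\mathrm E_m(D)=\mathrm E_{mk}(D_0)$, because an elementary matrix inside a diagonal block is a commutator of two elementary matrices outside the diagonal blocks.

\begin{definition}
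An automorphism of a twisted bundle $E$ over $\fU$ is \emph{special} if its class in $K_1(\mathcal End(E)_\gen)$ is trivial. Fix a \emph{reference bundle} $P$, that is, a twisted bundle over a dense open of $\fX$. A \emph{marking} of $E$ is an isomorphism $E\simeq P$ over some dense open of $\fU$. An isomorphism between marked bundles is \emph{special} if the resulting automorphism of $P$ is special.
\end{definition}

Being special is a local property, stable under composition, inversion and direct sums.

\subsection{The congruence filtration}
Let $E$ be a twisted bundle of rank $q$ over $\fU$, and let $\pi\in q\,\mathfrak m_K$ be non-zero. In any one argument only finitely many ranks occur, and we use the same $\pi$ for all of them. In a $\pi$-adically complete flat $\OO_K$-algebra $R$, the following hold for $k\geq1$.
\begin{itemize}
\item Every element of $1+q^2\pi^kR$ has a $q$-th root in $1+\pi^kR$. Indeed $(1+q\pi^kw)^q=1+q^2\pi^k(w+\pi^kw^2(\cdots))$, and one solves for $w$ by iteration.
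\item The only $q$-th root of unity in $1+\pi R$ is $1$. Indeed, for $w\in\pi R$, the element $(1+w)^q-1$ is $qw$ times a unit.
\end{itemize}

Choose a coherent lattice $\cL$ in the bundle of traceless endomorphisms of $E$. After multiplying it by a large power of $\pi$, we have
\begin{equation}\label{small}
\cL\cdot\cL\subset\OO_\fU\oplus\cL,\qquad \det(1+\tau\ell)\in1+q^2\tau^2\OO_\fU[\tau]\quad\text{for all }\ell\in\cL.
\end{equation}
So $\cA=\OO_\fU\oplus\cL$ is a sheaf of algebras. For $k\geq1$ we put
\[G_k=\{g\in1+\pi^k\cA:\ \det g=1\},\qquad\bL=\cL/\pi\cL.\]
The \emph{symbol} of $g\in G_k$ is the class of $\pi^{-k}(g-1)$ in $\cA/\pi\cA$.

\begin{lemma}\label{filtration}
Let $\fV\subset\fU$ be an affine open.
\begin{enumerate}
\item The $G_k(\fV)$ form a basis of neighbourhoods of $1$ in the group of automorphisms of determinant one. The group $G_1(\fV)$ is complete, and $[G_1,G_k]\subset G_{k+1}$.
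\item The symbol is an isomorphism $G_k(\fV)/G_{k+1}(\fV)\simeq\bL(\fV)$.
\item Every element of $G_3(\fV)$ is special.
\item If $\fV=\fV_{f_1}\cup\fV_{f_2}$, then $G_k(\fV_{f_1f_2})=G_k(\fV_{f_1})\cdot G_k(\fV_{f_2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\cA(\fV)$ is a complete, open and bounded subring of the algebra of endomorphisms.

For (2), let $\fV=\Spf A$. An element of $1+\pi^k\cA(\fV)$ is uniquely of the form $u(1+\pi^k\ell)$, with $u\in1+\pi^kA$ and $\ell\in\cL(\fV)$. By \eqref{small}, we have $\det(1+\pi^k\ell)=v^q$ with $v\in1+\pi^{2k}A$. The element has determinant one if and only if $u=v^{-1}$, and its symbol is then the class of $\ell$.

An element of $G_3(\fV)$ lies in $1+q^2\pi\cA(\fV)$, so it has a $q$-th root in $1+\pi\cA(\fV)$. The determinant of this root is a $q$-th root of unity in $1+\pi A$, hence equals $1$. Part (3) now follows from Lemma \ref{K1}(2).

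Finally $\bL(\fV_{f_1f_2})=\bL(\fV_{f_1})+\bL(\fV_{f_2})$, since $\fV$ is affine. Together with (1) and (2), this gives (4) by successive approximation.
\end{proof}

\subsection{Main theorem}
A \emph{chart} at a closed point $x\in\fX$ is an affine neighbourhood $\fV=\Spf A$ together with $s,t\in A$ such that $\fV_s\cup\fV_t=\fV\setminus\{x\}$. Let $E$ be a twisted bundle over $\fV\setminus\{x\}$ and let $g$ be an automorphism of $E$ over $\fV_{st}$. We write $E[g]$ for the bundle over $\fV\setminus\{x\}$ whose sections are the pairs $(v_1,v_2)$ of sections of $E$ over $\fV_s$ and $\fV_t$ with $v_1=gv_2$. We call $g$ \emph{extendable} if $E[g]$ extends to a twisted bundle over $\fV$.

\begin{definition}
The bundle $E$ is \emph{approximately extendable} at $x$ if there are arbitrarily small charts at $x$ on which the identity is a limit of extendable automorphisms of determinant one.
\end{definition}

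The existence theorem rests on the following hypothesis on $(X,\alpha)$.

\smallskip
\noindent$(\mathbf H_r)$ There are a model $\fX$, a reference bundle $P$, a finite open cover $(\fU_i)$ of $\fX$ and marked twisted bundles $F_i$ of rank $r$ over $\fU_i$, such that $F_i$ and $F_j$ are specially isomorphic near every point of $\fU_i\cap\fU_j$.

\begin{theorem}\label{main}
Assume $(\mathbf H_r)$. Then $X$ carries a twisted bundle of rank $mr$ for every $m\geq2$. If $X$ is smooth, it carries one of rank $r$.
\end{theorem}

\begin{proof}
Choose a dense open $\fW\subset\fX$ over which $P$ is defined, so small that the marking of each $F_i$ is defined over $\fW\cap\fU_i$. For each generic point $z$ of a one-dimensional component of $\fX\setminus\fW$, choose a neighbourhood $\mathfrak N_z$ which lies in some $\fU_{i(z)}$ and meets no other component of $\fX\setminus\fW$. Two different $\mathfrak N_z$ meet only inside $\fW$. We can therefore glue all the $F_{i(z)}|_{\mathfrak N_z}$ to $P|_\fW$ along the markings.

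The result is a marked bundle $F^\circ$ over $\fX\setminus S$, where $S$ is a finite set of closed points. By $(\mathbf H_r)$, it is specially isomorphic to $F_i$ near every point of $\fU_i\setminus S$. By Proposition \ref{approximation} below, $(F^\circ)^{\oplus m}$ is approximately extendable at the points of $S$ for $m\geq2$, and also for $m=1$ if $X$ is smooth. Proposition \ref{correction} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainintro}]
We may assume $n\geq2$. By Proposition \ref{hypothesis}, $(\mathbf H_r)$ holds for a power $r$ of $n$, and Theorem \ref{main} with $m=n$ gives (1). If $K$ is algebraically closed, the same proposition gives $(\mathbf H_n)$, whence (2) and (3).
\end{proof}

\section{Normal form around a closed point}

In this section $\fU\subset\fX$ is an affine open, $F$ is a twisted bundle over $\fU$, and $m\geq2$. We are also given a closed point $x\in\fU$ and a twisted bundle $E$ over $\fU\setminus\{x\}$. We assume that $E$ and $F^{\oplus m}$ are marked, and specially isomorphic near every point of $\fU\setminus\{x\}$. We will describe $E$ near $x$ by a single product of elementary matrices.

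\begin{proposition}\label{normal}
Let $\varphi_1\colon F^{\oplus m}\to E$ be a special isomorphism over a dense open of $\fU$. There are arbitrarily small charts $(\fV,s,t)$ at $x$ such that $\varphi_1$ is defined over $\fV_s$, and such that there is an isomorphism $\varphi_2\colon F^{\oplus m}\to E$ over $\fV_t$ with
\[\varphi_1^{-1}\varphi_2\in\mathrm E_m\big(\End(F|_{\fV_{st}})\big).\]
\end{proposition}

We first show that the two bundles can be identified along several curves at once.

\begin{lemma}\label{semilocal}
Let $T$ be a finite set of points of codimension one of $\fU$. Then $F^{\oplus m}$ and $E$ are specially isomorphic over a neighbourhood of $T$.
\end{lemma}

\begin{proof}
By induction we may assume that $T=T_1\sqcup T_2$ and that there are special isomorphisms $\psi_a\colon F^{\oplus m}\to E$ over opens $\fW_a\supset T_a$, for $a=1,2$. We may take $\fW_a$ dense: a generic point outside $\fW_a$ has a neighbourhood disjoint from $\fW_a$ over which the markings give a special isomorphism. By Lemma \ref{K1}(1), over a dense open $\fW\subset\fW_1\cap\fW_2$ we have
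\[h:=\psi_1^{-1}\psi_2=\prod_\nu e_{i_\nu j_\nu}(b_\nu),\qquad b_\nu\in\End(F|_\fW).\]

The semilocal scheme of the special fibre at $T$ consists of $T$ and of generic points. By prime avoidance, it has functions $f_1$ and $f_2$ whose zero sets are exactly $T_2$ and $T_1$. We spread them out and lift them. This gives an affine neighbourhood $\fV=\Spf A$ of $T$ and $f_1,f_2\in A$ generating the unit ideal, such that $\fV_{f_a}\subset\fW_a$, and such that $\fV_{f_1f_2}$ is dense in $\fV$ and contained in $\fW$. The zero set of $f_1f_2$ in $\Spec A_K$ has dimension at most one, so $f_1f_2$ is not a zero divisor in the reduced ring $A_K$. Put $B=\End(F|_\fV)$, and fix a congruence filtration for $F^{\oplus m}$ over $\fV$.

Choose $b'_\nu\in B[1/f_1f_2]$ close to $b_\nu$ over $\fV_{f_1f_2}$, and consider the polynomial
\[H(\tau)=\prod_\nu e_{i_\nu j_\nu}(\tau b'_\nu).\]
The polynomials $H(\tau)^{\pm1}-1$ are divisible by $\tau$, and the polynomials $(H(\tau)^{-1}H(1))^{\pm1}-1$ are divisible by $1-\tau$. Let $(f_1f_2)^N$ be a common denominator of the four quotients, and choose $c\in f_2^NA$ with $1-c\in f_1^NA$. Then
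\[h_1=H(c)\in\GL_m(B[1/f_1]),\qquad h_2=H(c)^{-1}H(1)\in\GL_m(B[1/f_2]).\]
Both are special, being generically products of elementary matrices. Over $\fV_{f_1f_2}$ we have
\[h=h_1\varepsilon h_2,\qquad\varepsilon=H(c)^{-1}\big(hH(1)^{-1}\big)H(c).\]
Since $c\in A$, the matrices $H(c)^{\pm1}$ stay bounded as the $b'_\nu$ tend to the $b_\nu$, although $c$ varies. Hence $\varepsilon$ tends to $1$. It has determinant one, so it lies in $G_3(\fV_{f_1f_2})$ for a good enough approximation.

By Lemma \ref{filtration}, we can write $\varepsilon=\varepsilon_1\varepsilon_2$ with $\varepsilon_a\in G_3(\fV_{f_a})$, and the $\varepsilon_a$ are special. The special isomorphisms $\psi_1h_1\varepsilon_1$ over $\fV_{f_1}$ and $\psi_2h_2^{-1}\varepsilon_2^{-1}$ over $\fV_{f_2}$ agree on the intersection, so they glue.
\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
We work in the local scheme of the special fibre at $x$, and make all choices by prime avoidance. Choose $s_0$ vanishing at $x$ and at no generic point, such that $\varphi_1$ is defined on $D(s_0)$. Let $T$ be the set of generic points of $V(s_0)$. Lemma \ref{semilocal} gives a special isomorphism $\varphi_2$ near $T$. Choose $t$ vanishing at $x$ and at no point of $T$, such that $\varphi_2$ is defined on $D(t)$. Then $V(s_0,t)=\{x\}$, and $V(t)$ has dimension one.

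By Lemma \ref{K1}(1), $\varphi_1^{-1}\varphi_2$ is a product of elementary matrices over an open $\fW$ containing the generic points of the local scheme. The set $D(t)\setminus\fW$ consists of finitely many points of codimension one. Choose $s_1$ vanishing at these points and at no generic point of $V(t)$, and put $s=s_0s_1$. Then $V(s,t)=\{x\}$ and $D(st)\subset\fW$. All these conditions spread to every small enough affine neighbourhood of $x$, where we lift $s$ and $t$.
\end{proof}

\section{Approximation by meromorphic gluings}

The goal of this section is the following statement.

\begin{proposition}\label{approximation}
Let $x$ be a closed point of an open $\fU\subset\fX$. Let $F$ over $\fU$ and $F^\circ$ over $\fU\setminus\{x\}$ be marked twisted bundles of rank $r$, specially isomorphic near every point of $\fU\setminus\{x\}$.
\begin{enumerate}
\item For $m\geq2$, the bundle $(F^\circ)^{\oplus m}$ is approximately extendable at $x$.
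\item If $X$ is smooth, then so is $F^\circ$.
\end{enumerate}
\end{proposition}

\subsection{Meromorphic gluings}\label{meromorphic}
Let $(\fV=\Spf A,s,t)$ be a chart and let $F$ be a twisted bundle over $\fV$. We write $B$, $\widehat B_s$, $\widehat B_t$, $\widehat B_{st}$ for the algebras of endomorphisms of $F$ over $\fV$, $\fV_s$, $\fV_t$, $\fV_{st}$. Consider the multiplicative sets
\[\cS=\bigcup_{k\geq0}(s^k+\pi A),\qquad\cT=\bigcup_{k\geq0}(t^k+\pi A).\]
Their elements are units in $A\langle1/s\rangle$ and in $A\langle1/t\rangle$ respectively. As in the proof of Lemma \ref{semilocal}, they are not zero divisors in $A_K$. Put
\[B_\cS=\cS^{-1}B,\qquad B_\cT=\cT^{-1}B,\qquad\cB=\cS^{-1}\cT^{-1}B.\]
These rings map to $\widehat B_s$, $\widehat B_t$ and $\widehat B_{st}$.

An element of $B_\cS$ which is close enough to $1$ in $\widehat B_s$ is a unit of $B_\cS$. Indeed, $\cS^{-1}A$ and $A\langle1/s\rangle$ agree modulo every power of $\pi$, so the determinant of such an element lies in $1+\pi\cS^{-1}A$, and this set consists of units. The same holds for $B_\cT$.

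\begin{lemma}\label{extension}
Let $s'\in\cS$ and $t'\in\cT$, and assume that $\Spec A_K$ is regular at the points of $V(s',t')$. Then every locally projective coherent $B$-module on $D(s')\cup D(t')\subset\Spec A_K$ extends to a finite projective $B$-module. In particular, every element of $\GL_m(B[1/s't'])$ is an extendable automorphism of $F^{\oplus m}$.
\end{lemma}

\begin{proof}
The ring $A/(s',t')$ has finite special fibre, so it is finite over $\OO_K$. Thus $V(s',t')$ is a finite set of regular points of codimension two. The direct image of the module is coherent and reflexive at these points, hence locally free over $A_K$ by the Auslander--Buchsbaum formula. A module over an Azumaya algebra which is projective over the centre is projective. For the last assertion, glue two free modules by the given matrix, extend, and restrict to $\fV_s$ and $\fV_t$, where $s'$ and $t'$ are invertible.
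\end{proof}

\begin{proof}[Proof of Proposition \ref{approximation}(1)]
Apply Proposition \ref{normal} to $E=(F^\circ)^{\oplus m}$, and put $h=\varphi_1^{-1}\varphi_2\in\mathrm E_m(\widehat B_{st})$. The singular locus of $\Spec A_K$ has dimension at most one. After adding a suitable element of $\mathfrak m_K$ to $s$, the set $V(s)$ meets this locus in finitely many points. After doing the same to $t$, the set $V(s,t)$ does not meet it. These changes do not affect $\fV_s$ and $\fV_t$.

Approximate the entries of the elementary factors of $h$ by elements of $B[1/st]$. This gives $H\in\mathrm E_m(B[1/st])$ arbitrarily close to $h$. The automorphism $g=\varphi_1H\varphi_2^{-1}=\varphi_1(Hh^{-1})\varphi_1^{-1}$ is close to $1$ and has determinant one. Moreover $E[g]\simeq F^{\oplus m}[H]$ extends by Lemma \ref{extension}.
\end{proof}

\subsection{Removing a direct summand}
To prove (2), we approximate $F^\circ\oplus F$ together with its subbundle $F$. The difficulty is to make the subbundle survive the approximation exactly. This is what the next lemma achieves.

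\begin{lemma}\label{bezout}
Let $a,b\in B[1/st]$ satisfy $\cB a+\cB b=\cB$ and $\det a\in1+\pi A[1/st]$. Then there are $v\in B_\cS$, $u\in B_\cT$ and $z\in\cB$ with
\[za+vb=u,\]
such that $v$ is arbitrarily close to $1$ in $\widehat B_s$ and $u$ is arbitrarily close to $1$ in $\widehat B_t$.
\end{lemma}

\begin{proof}
Write $a'a+b'b=1$ in $\cB$, and choose $s_1\in\cS$ and $t_1\in\cT$ such that $s_1t_1b$ and $s_1t_1b'$ lie in $B$. Write $\det a=1-\pi w/(st)^k$ with $w\in A$. For $N\geq1$ put
\[\tilde s=s_1s^{kN},\qquad\tilde t=t_1t^{kN},\qquad\theta=s_1t_1(\pi w)^N,\]
\[f=\frac{\theta}{\tilde s^2+\theta},\qquad f'=\frac{\theta}{\tilde t^2+\theta}.\]
The two denominators lie in $\cS$ and in $\cT$. We have $\theta\equiv\tilde s\tilde t$ modulo $\det a$, so
\[1-f-f'=\frac{\tilde s^2\tilde t^2-\theta^2}{(\tilde s^2+\theta)(\tilde t^2+\theta)}\]
is a multiple of $\det a$. By the Cayley--Hamilton theorem it lies in $\cB a$. Now set
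\[v=1+f(b'-1),\qquad u=1+f'(b-1).\]
The factor $s_1t_1$ of $\theta$ clears the denominators of $b'$ and $b$, so $v\in B_\cS$ and $u\in B_\cT$. The factor $(\pi w)^N$ shows that they tend to $1$ in $\widehat B_s$ and $\widehat B_t$ as $N\to\infty$. Finally
\[vb-u=(b-1)(1-f-f')-fa'a\in\cB a.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{approximation}(2)]
Let $\psi\colon F\to F^\circ$ be the isomorphism given by the markings over a dense open. Apply Proposition \ref{normal} with $m=2$, $E=F^\circ\oplus F$ and $\varphi_1=\psi\oplus1$, and put $h=\varphi_1^{-1}\varphi_2\in\mathrm E_2(\widehat B_{st})$. Through $\varphi_2$, the inclusion of the summand $F$ of $E$ and the projection onto it become a column $\sigma_0$ and a row $\rho_0$ with entries in $\widehat B_t$. They satisfy
\[\rho_0\sigma_0=1,\qquad h\sigma_0=\begin{pmatrix}0\\1\end{pmatrix}.\]

Choose a column $\sigma$ over $B[1/t]$ close to $\sigma_0$, and $H\in\mathrm E_2(B[1/st])$ close to $e_{12}(1)h$. Let $a$ and $b$ be the two entries of $H\sigma$. Both are close to $1$ in $\widehat B_{st}$, so $\det a\in1+\pi A[1/st]$. If $\rho$ is a row over $B[1/t]$ close to $\rho_0$, then $\rho\sigma$ is a unit of $B_\cT$. Hence $\sigma$ has a left inverse over $B_\cT$, and $\cB a+\cB b=\cB$.

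Take $u,v,z$ as in Lemma \ref{bezout}, with $u$ and $v$ so close to $1$ that they are units of $B_\cT$ and $B_\cS$. In $\widehat B_{st}$, the element $z=(u-vb)a^{-1}$ is close to $0$. Put
\[H'=\begin{pmatrix}1&-au^{-1}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\z&v\end{pmatrix}H\in\GL_2(\cB),\qquad\sigma'=\sigma u^{-1}.\]
As the approximations improve, $H'$ tends to $h$ over $\fV_{st}$ and $\sigma'$ tends to $\sigma_0$ over $\fV_t$. We also have the exact relation
\[H'\sigma'=\begin{pmatrix}0\\1\end{pmatrix}.\]
So the first row of $H'$ is an isomorphism from the cokernel of $\sigma'$, which is projective over $B_\cT$, to the free module of rank one, after both are extended to $\cB$. For suitable $s'\in\cS$ and $t'\in\cT$, it glues $B[1/s']$ and $B[1/t']^2/\sigma'B[1/t']$ into a locally projective module on $D(s')\cup D(t')$. Since $A_K$ is regular, Lemma \ref{extension} extends this module. We obtain a twisted bundle $F'$ of rank $r$ over $\fV$.

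It remains to compare $F'$ with $F^\circ$. The matrix $M=1+(\sigma'-\sigma_0)\rho_0$ is close to $1$ in $\GL_2(\widehat B_t)$ and satisfies $M\sigma_0=\sigma'$. Therefore
\[H'Mh^{-1}=\begin{pmatrix}g&0\\ *&1\end{pmatrix}\]
with $g\in\widehat B_{st}$ close to $1$. Identify $F'$ with $F^\circ$ by $\psi$ over $\fV_s$, and by the first component of $\varphi_2M^{-1}$ over $\fV_t$. The displayed relation then says that $F'\simeq F^\circ[\psi g\psi^{-1}]$ over $\fV\setminus\{x\}$.

Finally $\det g=\det v\cdot\det M$ is the product of a function over $\fV_s$ and a function over $\fV_t$, both close to $1$. Divide $g$ by their $r$-th roots close to $1$. This does not change the isomorphism class of $F^\circ[\psi g\psi^{-1}]$, and it makes the determinant equal to one.
\end{proof}

\section{Global correction}

In this section we pass from approximate extensions to an exact one.

\begin{proposition}\label{correction}
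Let $S\subset\fX$ be a finite set of closed points. Let $E$ be a twisted bundle over $\fX\setminus S$ which is approximately extendable at each point of $S$. Then $X$ carries a twisted bundle of the same rank.
\end{proposition}

Fix a lattice $\cL$ and the groups $G_k$ for $E$ over $\fX\setminus S$. The singular locus of $X$ specializes into a closed subset of $\fX$ of dimension at most one. Outside this subset and outside $S$, choose a finite set $Y$ of closed points meeting every irreducible component of $\fX$. Put $\Sigma=S\cup Y$.

For $x\in\Sigma$, choose a chart $(\fV^x,s_x,t_x)$ with $\fV^x\cap\Sigma=\{x\}$. For $x\in S$ we take one on which the identity is a limit of extendable automorphisms of determinant one. For $x\in Y$ we take one with regular generic fibre. Choose a finite affine cover $\fC=(\fC_i)$ of $\fX\setminus\Sigma$, with a totally ordered index set. We require that for every $x\in\Sigma$ it contain $\fV^x_{s_x}$ and $\fV^x_{t_x}$, under indices $x'<x''$ which are all distinct. Intersections are written $\fC_{ij}$.

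\subsection{The linear problem}
Put $\Lambda=\OO_K/\pi$.

\begin{lemma}\label{top}
Let $Z$ be a separated $\Lambda$-scheme of finite presentation and dimension two, and let $\cF$ be a finitely presented $\OO_Z$-module. Then $\HH^2(Z,\cF)$ is a finitely generated $\Lambda$-module. It vanishes if no two-dimensional component of $Z$ is proper.
\end{lemma}

\begin{proof}
The ring $\Lambda$ is a filtered union of Artinian local rings, so $(Z,\cF)$ descends to a pair $(Z_0,\cF_0)$ over such a ring $\Lambda_0$. For dimension reasons, the functor $M\mapsto\HH^2(Z_0,\cF_0\otimes_{\Lambda_0}M)$ is right exact, and it commutes with direct sums. Hence $\HH^2(Z,\cF)=\HH^2(Z_0,\cF_0)\otimes_{\Lambda_0}\Lambda$.

By d\'evissage we are reduced to a coherent sheaf on a separated integral surface over a field. If the surface is proper, its cohomology is finite-dimensional. If it is not, its $\HH^2$ vanishes by Lichtenbaum's theorem \cite{Kle}.
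\end{proof}

\begin{lemma}\label{linear}
We have $\check\HH{}^2(\fC,\bL)=0$. Moreover, the cokernel $Q$ of
\[Z^1(\fC,\bL)\longrightarrow\bigoplus_{x\in\Sigma}\bL(\fC_{x'x''}),\qquad\beta\longmapsto(\beta_{x'x''})_x,\]
is generated over $\Lambda$ by finitely many elements $u_{y,j}\in\bL(\fC_{y'y''})$ with $y\in Y$.
\end{lemma}

\begin{proof}
Let $Z=\fX\otimes\Lambda$, and extend $\bL$ to a finitely presented module $\cF$ on $Z$. No component of $Z\setminus Y$ or of $Z\setminus\Sigma$ is proper. So $\HH^2$ vanishes on both by Lemma \ref{top}, which gives the first claim.

Since $\fV^x$ is affine, the local cohomology group $\HH^2_x(Z,\cF)$ is the quotient of $\bL(\fC_{x'x''})$ by the images of $\bL(\fC_{x'})$ and $\bL(\fC_{x''})$. These images come from coboundaries. The exact sequence
\[\HH^1(Z\setminus\Sigma,\cF)\to\bigoplus_{x\in\Sigma}\HH^2_x(Z,\cF)\to\HH^2(Z,\cF)\to0\]
therefore identifies $Q$ with $\HH^2(Z,\cF)$, which is finitely generated. As $\HH^2(Z\setminus Y,\cF)=0$, the summands with $x\in Y$ already surject onto it.
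\end{proof}

\subsection{Families of commutators}
We now realize each generator of $Q$ as the derivative of a family of extendable automorphisms. For $y\in Y$, let $\cB_y$ be the ring $\cB$ of \S\ref{meromorphic} attached to $E|_{\fV^y}$. Every element of the group $\cB_y^\times$ is extendable, by Lemma \ref{extension}.

\begin{lemma}\label{families}
There is an integer $N\geq1$ with the following property. For all $y\in Y$ and $u\in\bL(\fC_{y'y''})$, there is a map $\chi_u\colon\OO_K\to G_N(\fC_{y'y''})$ with values in the image of $\cB_y^\times$, such that for $\lambda,\mu\in\OO_K$ and $k\geq N$ the element
\[\chi_u(\lambda+\pi^{k-N}\mu)\,\chi_u(\lambda)^{-1}\]
lies in $G_k$ and has symbol $\mu u$.
\end{lemma}

\begin{proof}
The Lie algebra of traceless endomorphisms is perfect. So there is $c\geq1$ such that, for all $y\in Y$, every element of $\pi^{c-1}\cL(\fV^y)$ is a sum of brackets of elements of $\cL(\fV^y)$. Put $N=3c-1$.

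Write $s,t$ for $s_y,t_y$. Lift $u$ to an element $\tilde u=\ell/(st)^e$ with $\ell\in\cL(\fV^y)$. Then
\[\pi^{c-1}\tilde u=\sum_\nu(a_\nu b_\nu-b_\nu a_\nu),\qquad a_\nu\in s^{-e}\cL(\fV^y),\quad b_\nu\in t^{-e}\cL(\fV^y).\]
By \eqref{small}, the elements $U_\nu=1+\pi^c\lambda a_\nu$ and $V_\nu=1+\pi^cb_\nu$ are units of $B_\cS$ and $B_\cT$ respectively. Put
\[\chi_u(\lambda)=\prod_\nu U_\nu V_\nu U_\nu^{-1}V_\nu^{-1}.\]
This lies in $\cB_y^\times$ and has determinant one. Its $\nu$-th factor equals $1+\pi^{2c}\lambda(a_\nu b_\nu-b_\nu a_\nu)U_\nu^{-1}V_\nu^{-1}$. Hence
\[\chi_u(\lambda)=1+\pi^N\lambda\tilde u+\pi^{N+1}\Phi(\lambda),\]
where $\Phi$ is a restricted power series with coefficients in $\cA(\fC_{y'y''})$. The assertions follow from this formula.
\end{proof}

\subsection{Successive approximation}

\begin{proof}[Proof of Proposition \ref{correction}]
For $x\in S$, choose an extendable $g_x\in G_N(\fC_{x'x''})$. For a family $\lambda=(\lambda_{y,j})$ of elements of $\OO_K$, put
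\[g_x(\lambda)=g_x\quad(x\in S),\qquad g_y(\lambda)=\prod_j\chi_{u_{y,j}}(\lambda_{y,j})\quad(y\in Y).\]
These automorphisms are extendable for every $\lambda$. We look for $\lambda$ and a cocycle $\gamma=(\gamma_{ij})_{i<j}$ of $\fC$ with values in $G_N$ such that $\gamma_{x'x''}=g_x(\lambda)$ for all $x\in\Sigma$.

Suppose that $\lambda$ and a cochain $\gamma$ with values in $G_N$ satisfy, for some $k\geq N$,
\begin{equation}\label{level}
\gamma_{ij}\gamma_{jl}\gamma_{il}^{-1}\in G_k\quad(i<j<l),\qquad\gamma_{x'x''}\,g_x(\lambda)^{-1}\in G_k\quad(x\in\Sigma).
\end{equation}
For $k=N$ this holds with $\gamma=1$ and $\lambda=0$. Since $G_k/G_{k+1}$ is central, the symbols of the first family form a $2$-cocycle with values in $\bL$. It is a coboundary by Lemma \ref{linear}. After multiplying $\gamma$ by a cochain with values in $G_k$, we may thus assume that the first family lies in $G_{k+1}$.

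Let $(\delta_x)_x$ be the symbols of the second family. By Lemma \ref{linear}, there are $\beta\in Z^1(\fC,\bL)$ and $\mu_{y,j}\in\OO_K$ with
\[(\delta_x)_x=(\beta_{x'x''})_x+\sum_{y,j}\mu_{y,j}u_{y,j}.\]
Multiply $\gamma$ by a cochain with values in $G_k$ and symbol $-\beta$, and replace $\lambda$ by $\lambda+\pi^{k-N}\mu$. By Lemma \ref{families}, \eqref{level} now holds with $k+1$ in place of $k$. The resulting sequences converge, and their limits are the desired $\gamma$ and $\lambda$.

Reglue the restrictions $E|_{\fC_i}$ by $\gamma$ to get a twisted bundle $E'$ over $\fX\setminus\Sigma$. Its restriction to $\fV^x\setminus\{x\}$ is $E[g_x(\lambda)]$, so it extends over $\fV^x$. Two different $\fV^x$ meet only inside $\fX\setminus\Sigma$. Hence these extensions glue with $E'$ to a twisted bundle on $X$.
\end{proof}

\section{On the hypothesis $(\mathbf H_r)$}

It remains to prove the following.

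\begin{proposition}\label{hypothesis}
Let $\alpha$ have order $n\geq2$. Then $(\mathbf H_r)$ holds for some power $r$ of $n$. If $K$ is algebraically closed, then $(\mathbf H_n)$ holds.
\end{proposition}

\subsection{Local existence}
Let $z$ be a point of the Berkovich spectrum of an affinoid open $U\subset X$, with completed residue field $\mathcal H(z)$. A neighbourhood of $z$ will mean a rational subset of $U$ containing $z$ in its Berkovich interior. If we choose one for each $z$, finitely many of them cover $U$ by compactness.

\begin{lemma}\label{residue}
If $K$ is algebraically closed, then $\mathcal H(z)$ has cohomological dimension at most two, and every class in $\Br(\mathcal H(z))[n]$ has index dividing $n$.
\end{lemma}

\begin{proof}
By Noether normalization and Krasner's lemma, $\mathcal H(z)$ is the completion of a finitely generated extension $L/K$ of transcendence degree at most two. It has the same absolute Galois group as the henselization of $L$. This gives the first claim. It also shows that a class in $\Br(\mathcal H(z))[n]=\HH^2(\mathcal H(z),\mu_n)$ comes from $\Br(L')[n]$ for a finite extension $L'/L$. Over $L'$ the index equals the period, by de Jong's theorem \cite{dJ} or by Tsen's theorem.
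\end{proof}

\begin{lemma}\label{local}
There are a finite affinoid cover $(U_i)$ of $X$ and twisted bundles $F_i$ on $U_i$ of a common rank $d=n^k$, with $k\geq1$. If $K$ is algebraically closed, one can take $d=n$.
\end{lemma}

\begin{proof}
Lift $\alpha$ to $\HH^2_{\et}(X,\mu_n)$. For an affinoid open $U$ we have $\HH^2_{\et}(U,\mu_n)=\HH^2_{\et}(\Spec\OO(U),\mu_n)$ by \cite[\S3.2]{Hub}. As $\Br=\Br'$ for affine schemes \cite[Chapter II, Theorem 1]{Gab}, there is a twisted bundle $E$ on $U$.

At a Berkovich point $z$ of $U$, the index of $\alpha$ over $\mathcal H(z)$ divides some $d=n^k$ with $k\geq1$. If $K$ is algebraically closed, we can take $d=n$ by Lemma \ref{residue}. Then $\End(E^{\oplus d})\otimes\mathcal H(z)$ contains an idempotent of reduced rank $d$. Approximate it by a section near $z$ and apply Newton's iteration. We get an idempotent on a neighbourhood of $z$, whose image is a twisted bundle of rank $d$. We conclude by compactness, taking direct sums to make the ranks equal.
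\end{proof}

\subsection{Compatibility on overlaps}

\begin{proof}[Proof of Proposition \ref{hypothesis}]
Take $U_i$, $F_i$ and $d$ as in Lemma \ref{local}. Since $d\alpha=0$, the gerbe carries an invertible sheaf $\mathcal M$ of weight $d$. Each $\det F_i\otimes\mathcal M^{-1}$ is an ordinary line bundle. After refining the cover, we may therefore fix isomorphisms $\det F_i\simeq\mathcal M$. Put $e=1$ if $K$ is algebraically closed and $e=d$ otherwise, and let $E_i=F_i^{\oplus e}$. The determinant of a morphism $E_i\to E_j$ is now a function.

Let $z$ be a Berkovich point of the affinoid $U_i\cap U_j$. We claim that there is an isomorphism $E_i\to E_j$ of determinant one near $z$. Over $\mathcal H(z)$ there is an isomorphism $F_i\to F_j$, because modules of equal dimension over a central simple algebra are isomorphic. Let $u$ be its determinant. If $K$ is algebraically closed, $u$ is a reduced norm by Lemmas \ref{residue} and \ref{K1}(3), so we can arrange $u=1$. Otherwise, the sum of $d$ copies has determinant $u^d$, and we multiply one copy by $u^{-1}$. In both cases we get an isomorphism $E_i\to E_j$ of determinant one over $\mathcal H(z)$. Approximate it by a morphism defined near $z$. On a small neighbourhood its determinant is close enough to $1$ to have a $de$-th root, and dividing by this root proves the claim.

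By compactness, $U_i\cap U_j$ is covered by finitely many rational subsets $U_{ijl}$ with isomorphisms $g_{ijl}\colon E_i\to E_j$ of determinant one. Choose a model $\fX$ on which the $U_i$ and the $U_{ijl}$ come from opens $\fU_i$ and $\fU_{ijl}$. The specialization map is surjective, so these cover $\fX$ and $\fU_i\cap\fU_j$ respectively.

For each generic point $\xi$ of $\fX$, choose $j$ with $\xi\in\fU_j$, and let the reference bundle $P$ be $E_j$ near $\xi$. Whenever $\xi\in\fU_i$, mark $E_i$ near $\xi$ by one of the $g_{ijl}$. Every $g_{ijl}$ then induces an automorphism of $P$ of determinant one, and so a class in $SK_1$ of a product of central simple algebras of index dividing $d$.

If $K$ is algebraically closed, these classes vanish by Lemmas \ref{generic} and \ref{K1}(3), so the $E_i$ satisfy $(\mathbf H_n)$. In general they are killed by $d$, by Lemma \ref{K1}(2). The isomorphisms $g_{ijl}^{\oplus d}$ are then special for the reference bundle $P^{\oplus d}$, and the bundles $E_i^{\oplus d}$ satisfy $(\mathbf H_{d^2e})$.
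\end{proof}

\begin{thebibliography}{Sch05}

\bibitem[Art91]{Art} I.~V. Artamkin, \emph{Deforming torsion-free sheaves on an algebraic surface}, Math. USSR-Izv. \textbf{36} (1991), 449--485.

\bibitem[BL93]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Formal and rigid geometry I. Rigid spaces}, Math. Ann. \textbf{295} (1993), 291--317.

\bibitem[Bra19]{Bra} D.~Bragg, \emph{Lifts of twisted K3 surfaces to characteristic 0}, arXiv:1912.06961.

\bibitem[dJ]{dJG} A.~J. de Jong, \emph{A result of Gabber}, preprint.

\bibitem[dJ04]{dJ} A.~J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. \textbf{123} (2004), 71--94.

\bibitem[Dra83]{Dra} P.~K. Draxl, \emph{Skew fields}, London Math. Soc. Lecture Note Ser. 81, Cambridge University Press, 1983.

\bibitem[EN83]{EN} G.~Elencwajg and M.~S. Narasimhan, \emph{Projective bundles on a complex torus}, J. reine angew. Math. \textbf{340} (1983), 1--5.

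\bibitem[Gab81]{Gab} O.~Gabber, \emph{Some theorems on Azumaya algebras}, in: Groupe de Brauer, Lecture Notes in Math. 844, Springer, 1981, 129--209.

\bibitem[GB07]{GB} N.~Grenier-Boley, \emph{On the triviality of certain Whitehead groups}, Math. Proc. R. Ir. Acad. \textbf{107A} (2007), 183--193.

\bibitem[GJ26]{GJ} S.~Gilles and D.~Junger, \emph{$\mathbb G_m$-cohomology of $p$-adic Stein spaces}, arXiv:2605.04696.

\bibitem[Gro68]{Gro} A.~Grothendieck, \emph{Le groupe de Brauer I, II}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 46--87.

\bibitem[Heu22]{Heu} B.~Heuer, \emph{Line bundles on rigid spaces in the $v$-topology}, Forum Math. Sigma \textbf{10} (2022), e82.

\bibitem[Hot23]{Hot} J.~Hotchkiss, \emph{The period-index problem for complex tori}, arXiv:2301.09293.

\bibitem[HS03]{HS} D.~Huybrechts and S.~Schr\"oer, \emph{The Brauer group of analytic K3 surfaces}, Int. Math. Res. Not. (2003), 2687--2698.

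\bibitem[Hub96]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Math. E30, Vieweg, 1996.

\bibitem[Kle67]{Kle} S.~L. Kleiman, \emph{On the vanishing of $H^n(X,F)$ for an $n$-dimensional variety}, Proc. Amer. Math. Soc. \textbf{18} (1967), 940--944.

\bibitem[Lie08]{Lie} M.~Lieblich, \emph{Twisted sheaves and the period-index problem}, Compos. Math. \textbf{144} (2008), 1--31.

\bibitem[Mat20]{Mat} S.~Mathur, \emph{Experiments on the Brauer map in high codimension}, arXiv:2002.12205.

\bibitem[Qui76]{Qui} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[Sch01]{Sch01} S.~Schr\"oer, \emph{There are enough Azumaya algebras on surfaces}, Math. Ann. \textbf{321} (2001), 439--454.

\bibitem[Sch05]{Sch05} S.~Schr\"oer, \emph{Topological methods for complex-analytic Brauer groups}, Topology \textbf{44} (2005), 875--894.

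\bibitem[Sus85]{Sus} A.~A. Suslin, \emph{Algebraic $K$-theory and the norm-residue homomorphism}, J. Soviet Math. \textbf{30} (1985), 2556--2611.

\bibitem[vdP82]{vdP} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compositio Math. \textbf{45} (1982), 165--198.

\bibitem[Yan75]{Yan} V.~I. Yanchevski\u{\i}, \emph{Commutants of simple algebras with a surjective reduced norm}, Dokl. Akad. Nauk SSSR \textbf{221} (1975), 1056--1058.

\end{thebibliography}
\end{document}
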